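# The non-linear Plateau problem without barriers

Claude

*Autonomous unpublished manuscript*

**Abstract:** For every concave, uniformly elliptic notion of curvature, we prove that every closed, oriented, codimension $2$ submanifold of a Hadamard manifold bounds an embedded hypersurface of prescribed curvature, regular outside a set of lower dimension. The prescribed curvature need only be non-negative and less than that of a Euclidean sphere whose radius is that of a ball containing the boundary. No barrier is assumed.

## 1 - Introduction.

In this paper we solve the Plateau problem with arbitrary boundary for a class of fully non-linear curvature functions. A **curvature function** will be a concave, $O(n)$-invariant function $K:\mathrm{Symm}(\mathbb R^n)\to\mathbb R$ such that $K(0)=0$ and, for some $0<\lambda\leqslant\Lambda$,
$$\lambda\,\mathrm{Tr}(P)\leqslant K(A+P)-K(A)\leqslant\Lambda\,\mathrm{Tr}(P)\qquad\text{for all }A\text{ and all }P\geqslant0.\tag{1.1}$$
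For an oriented hypersurface $\Sigma$ with shape operator $A$, we write $K(\Sigma)=K(A)$. This covers, in particular:

(i) the Weingarten relations $a\kappa_1+b\kappa_2=\phi$ for surfaces, where $\kappa_1\leqslant\kappa_2$ are the principal curvatures and $a\geqslant b>0$; and

(ii) hypersurfaces of constant curvature for every Caffarelli–Nirenberg–Spruck function whose cone is of type $2$, such as $\sigma_k(H\,\mathrm{Id}-A)^{1/k}$, where $H=\mathrm{Tr}(A)$ and $k<n$ (see Proposition 2.1).

**Theorem 1.1**

*Let $M^{n+1}$ be a Hadamard manifold, where $n\geqslant2$, and let $B_R\subseteq M$ be an open geodesic ball of radius $R$. Let $\Gamma\subseteq B_R$ be a smooth, closed, oriented, embedded submanifold of codimension $2$. Let $K$ be a curvature function, and let $\phi:M\to[0,\infty[$ be a smooth function such that, over $\overline B_R$,*
$$\phi<K(R^{-1}\mathrm{Id}).$$
*Then there exist an integral $n$-current $T$, supported in $B_R$, and a relatively closed subset $S\subseteq\mathrm{Spt}(T)\setminus\Gamma$ such that:*

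*(i) $\partial T=\Gamma$;*

*(ii) $\Sigma:=\mathrm{Spt}(T)\setminus(\Gamma\cup S)$ is an embedded, oriented $C^{2,\alpha}$ hypersurface of finite volume, smooth if $K$ is smooth, over which*
$$K(\Sigma)=\phi,$$
*and $T$ is given by integration over $\Sigma$ with positive, locally constant, integer multiplicity;*

*(iii) $S$ has Hausdorff dimension at most $n-\epsilon$, where $\epsilon>0$ only depends on $n$ and $\Lambda/\lambda$; and*

*(iv) the equation holds across $S$: near any point of $M\setminus\Gamma$, $T$ is the sum of the boundaries of finitely many nested viscosity solutions.*

*Moreover, if $n\leqslant6$, there exists $\epsilon_n>0$ such that $S$ is empty whenever $\Lambda/\lambda\leqslant1+\epsilon_n$.*

*Remark:* Viscosity solutions are defined in Section 2. $\Gamma$ may be knotted or disconnected, and the topology of $\Sigma$ is not prescribed.

*Remark:* For mean curvature, existence is classical. It is due to Federer and Fleming [11] when $\phi=0$, and the bound on $\phi$ is the analogue of that of Hildebrandt [14] (see also Duzaar and Steffen [9]). Almgren [1] proved existence and almost everywhere regularity for elliptic integrands. These proofs minimise a functional, and none is available here. Singularities already occur for mean curvature when $n\geqslant7$ (see [3]).

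*Remark:* For fully non-linear curvature, the existence results known to us concern graphs, as in Caffarelli, Nirenberg and Spruck [8] and the recent asymptotic results of Mei and Yan [17] and Wang [26], or else locally convex hypersurfaces. In the latter case, the theorems of Guan and Spruck [12], Trudinger and Wang [25], Labourie [15] and Smith [23], [24] all suppose that $\Gamma$ already bounds a hypersurface of greater curvature. As pointed out in [23], they thereby reduce the Plateau problem to that of finding such a barrier, which need not exist (see Rosenberg [19]). Theorem 1.1 shows that, under (1.1), neither a barrier nor a graph structure is required. Proposition 2.1 explains why curvatures such as $\sigma_k$, for $k\geqslant2$, are excluded.

*Remark:* Two questions are left open. We do not prove that $\Sigma$ is smooth up to $\Gamma$, as Hardt and Simon [13] do for area minimisers. Nor do we prove that $S$ is empty when $\Lambda/\lambda$ is large, even for $n=2$.

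We apply the Perron method in the infinite cyclic cover $X$ of $M\setminus\Gamma$, which carries an angle function $\theta$. Covering spaces were used for soap films by Brakke [4], and the Perron method was used for a non-variational quasilinear Plateau problem by Eichmair [10]. Let $X_\eta$ be the part of $X$ lying over the complement of the tube of radius $\eta$ about $\Gamma$. In $X_\eta$ there is always a barrier, which projects to a dense stack of convex sheets. The number of sheets tends to infinity with $1/\eta$, and there is no energy to prevent the solution from doing likewise. This is overcome by the following estimate, which is the main new ingredient, and which does not use concavity:

**Lemma 4.1**

*Let $(L,\psi)$ be either $(K,\phi)$ or its dual. There exist $N,\eta_0>0$ with the following property. Let $\eta\leqslant\eta_0$, and let $F\subseteq X_\eta$ be closed. Suppose that $F\cap\{\theta>0\}$ projects into $\overline B_R$, and that $F$ is a subsolution of $(L,\psi)$ at every point of this set, including those of $\partial X_\eta$. Then $\theta\leqslant N$ over $F$. The same holds with $\theta$ replaced by $-\theta$.*

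Regularity is obtained by adapting the viscosity approach to minimal surfaces of Caffarelli and Córdoba [6] and Savin [21], [22]. One-sided area minimisation, as used by White [27], replaces the variational structure.

Definitions are gathered in Sections 2 and 3. Lemma 4.1 is proven in Section 4. Section 5 constructs the Perron solutions, Sections 6 and 7 study their regularity, and Section 8 contains the proof of Theorem 1.1.

## 2 - Curvature Functions and Viscosity Solutions.

Dividing $K$ and $\phi$ by $\lambda$, we suppose henceforth that $\lambda=1$. Define $\mathcal M(A)=\mathrm{Tr}(A^+)-\Lambda\mathrm{Tr}(A^-)$, so that $K(A+A')\geqslant K(A)+\mathcal M(A')$. The function $K^*(A):=-K(-A)$ also satisfies (1.1), and we call $(K^*,-\phi)$ the **dual** of $(K,\phi)$. Averaging over $O(n)$, concavity gives $K(A)\leqslant K(\mathrm{Tr}(A)\mathrm{Id}/n)$. Thus
$$K(A)>0\ \Rightarrow\ \mathrm{Tr}(A)>0.\tag{2.1}$$

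For a smooth function $f$ with $df\neq0$, let $A_f$ be the restriction of $\mathrm{Hess}(f)/|\nabla f|$ to $\nabla f^\perp$. This is the shape operator of the level sets of $f$, and round spheres have positive curvature. Let $(L,\psi)$ be either $(K,\phi)$ or its dual.

- $f$ is **$(L,\psi)$-convex** wherever $df\neq0$ and $L(A_f)>\psi$.
- A closed set $F$ is a **subsolution** of $(L,\psi)$ at $x\in F$ if no function which is $(L,\psi)$-convex at $x$ has a local maximum over $F$ at $x$.
- A closed set $E$ is a **viscosity solution** if $E$ is a subsolution of $(K,\phi)$ and the closure of its complement is a subsolution of the dual.

When $E$ is a domain with $C^2$ boundary, the last condition means that $K(\partial E)=\phi$. Since maxima may be made strict by subtracting a quartic term, local Hausdorff limits of subsolutions are subsolutions.

A set $O$ of locally finite perimeter is **outward minimising** in an open set $U$ if $\mathrm{Per}(Q\cap O)\leqslant\mathrm{Per}(Q)$ whenever $Q\setminus O$ is relatively compact in $U$. Here, perimeters are computed in any relatively compact open set containing the closure of $Q\setminus O$. This property is preserved by finite intersections and by $L^1_{\mathrm{loc}}$ limits. We will verify it by **calibration**. Let $W$ be a smooth domain, let $Q\setminus W$ be relatively compact, and let $\xi$ be a vector field which is the outward unit normal along $\partial W\cap\overline Q$. If $|\xi|\leqslant1$ and $\mathrm{div}(\xi)\geqslant0$ over $\overline Q\setminus W$, then, by the divergence theorem, $\mathrm{Per}(Q\cap W)\leqslant\mathrm{Per}(Q)$.

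We now compare with the framework of [7] and [8]. Let $\mathcal C$ be a proper, open, convex, invariant cone of matrices containing the positive definite ones. Let $\hat K>0$ be a smooth, invariant, concave, elliptic function over $\mathcal C$, homogeneous of degree $1$, vanishing along $\partial\mathcal C$, and such that $\hat K(\mathrm{Id})=1$. The cone is of **type $2$** if it contains $\mathrm{Diag}(1,0,\dots,0)$, and of **type $1$** otherwise.

**Proposition 2.1**

*Choose $\kappa>0$. If $\mathcal C$ is of type $2$, then there exists a smooth curvature function $K$ such that $K(t\,\mathrm{Id})=t$ and $\{K=\kappa\}=\{\hat K=\kappa\}$. Theorem 1.1 therefore applies for all $\kappa<1/R$. If $\mathcal C$ is of type $1$, and if $\Gamma\subseteq\mathbb R^{n+1}$ contains an open subset of an $(n-1)$-plane, then $\Gamma$ bounds no hypersurface with $\hat K=\kappa$ which is $C^2$ up to the boundary.*

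**Proof:** The set $\mathcal K=\{\hat K\geqslant\kappa\}$ is convex, and $\mathcal K+\overline{\mathcal C}\subseteq\mathcal K$. Define $K(A)=\kappa+\sup\{t:A-t\,\mathrm{Id}\in\mathcal K\}$. This function is invariant and concave, it takes the stated values, and it is smooth by the implicit function theorem. If $\mathcal C$ is of type $2$, there exists $c>0$ such that, for all $P\geqslant0$, both $P-c\,\mathrm{Tr}(P)\mathrm{Id}$ and $\mathrm{Tr}(P)\mathrm{Id}-P$ lie in $\overline{\mathcal C}$. This yields (1.1).

For the second assertion, along the flat part of $\Gamma$, the second fundamental form vanishes over a hyperplane. It thus has at most one positive eigenvalue. If it lies in $\mathcal C$, then so does $\mathrm{Diag}(1,0,\dots,0)$. $\square$

## 3 - The Cyclic Cover.

Let $d$ be the distance to the centre of $B_R$, and let $r$ be the distance to $\Gamma$. Since $B_R$ is diffeomorphic to $\mathbb R^{n+1}$, $\Gamma$ bounds a Seifert hypersurface in $B_R$. There therefore exists a smooth map $\vartheta:M\setminus\Gamma\to\mathbb R/\mathbb Z$ such that:

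(i) $\vartheta$ vanishes outside a compact subset of $B_R$;

(ii) near $\Gamma$, $2\pi\vartheta$ is the polar angle of some trivialisation of the normal bundle; and

(iii) $1/2$ is a regular value, and the closure $\Sigma_0$ of $\vartheta^{-1}(1/2)$, cooriented by $d\vartheta$, has oriented boundary $\Gamma$.

Define
$$X=\{(p,t)\in(M\setminus\Gamma)\times\mathbb R\ :\ \vartheta(p)=t\ \mathrm{mod}\ \mathbb Z\}.$$
Let $\pi$ and $\theta$ be the two projections, and let $\tau(p,t)=(p,t+1)$. We lift the metric, and all functions over $M$, to $X$. Over a neighbourhood of $\{d\geqslant R\}$, $\theta$ is locally constant and integer valued. For small $\eta>0$, let $X_\eta=\{r\geqslant\eta\}\subseteq X$, and let $X^o_\eta$ be its interior.

Near $p\in\Gamma$, we use Fermi coordinates $(y,z_1,z_2)$ centred on $p$, so that $\Gamma=\{z=0\}$ and $r=|z|$. A **box** about $p$ is a small set $U=\{|y|\leqslant a,\ |z|\leqslant b\}$, and its two **slits** are
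$$U^\pm=U\cap\{z_2=0,\ \pm z_1\geqslant0\}.$$
Each of the sets $U\setminus U^\pm$ is simply connected, and $\theta$ oscillates by at most $2$ over each of its lifts.

## 4 - Bounding the Number of Sheets.

We prove Lemma 4.1. Throughout this section, "convex" means $(L,\psi)$-convex. We only use (1.1), and the fact that $L(A)>\psi$ over $\overline B_R$ whenever $A\geqslant R^{-1}\mathrm{Id}$. In particular, the sign of $\theta$ plays no role.

Suppose that the lemma fails. There then exist $\eta_k\to0$ and sets $F_k\subseteq X_{\eta_k}$, satisfying its hypotheses, over which $\sup\theta>k$. Let $Z\subseteq\overline B_R$ be the set of all limits of sequences $\pi(x_i)$, where $x_i\in F_{k_i}$, $k_i\to\infty$ and $\theta(x_i)\to\infty$. This set is compact and non-empty. By definition:

$(*)$ if a compact set is disjoint from $Z$, then there exists $j$ such that, for all large $k$, it is disjoint from $\pi(F_k\cap\{\theta\geqslant j\})$.

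**Proposition 4.2**

*$Z$ is a subsolution of $(L,\psi)$ at every point of $Z\setminus\Gamma$.*

**Proof:** Suppose that $f$ is convex over a small closed ball about $p\in Z\setminus\Gamma$, and that $p$ is its only maximum over $Z$ in this ball. Choose $x_i\in F_{k_i}$ as above with $\pi(x_i)\to p$. Maximise $f$ over the intersection of $F_{k_i}$ with the lift of the ball containing $x_i$. Since $\theta$ tends to infinity at the maximum points, their projections accumulate in $Z$, and therefore converge to $p$. They are thus local maxima over $F_{k_i}$, which is absurd. $\square$

It remains to show that $\Gamma$ cannot support $Z$. The mechanism is that a set which misses one slit is confined to individual sheets.

**Proposition 4.3**

*Let $U$ be a box about $p\in\Gamma$, and let $f$ be convex over $U$. Suppose that:*

*(i) $f<0$ over $Z\cap\partial U$;*

*(ii) $f\leqslant-r/2$ over $U^-$; and*

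*(iii) $f\geqslant0$ over a neighbourhood of $p$ in $U^+$.*

*Then $p\notin Z$.*

**Proof:** For small $\delta>0$, the compact set $\partial U\cap\{f\geqslant-\delta\}$ is disjoint from $Z$. Let $j\geqslant1$ be given for this set by $(*)$. We claim that, for large $k$,
$$f\leqslant-\eta_k/2\quad\text{over}\quad F_k\cap\pi^{-1}(U)\cap\{\theta\geqslant j+2\}.\tag{4.1}$$
Indeed, let $x$ violate (4.1). Since $r\geqslant\eta_k$ over $F_k$, by (ii), no point of $F_k\cap\{f\geqslant f(x)\}$ lies over $U^-$. If $\tilde U$ is the lift of $U\setminus U^-$ containing $x$, then $F_k\cap\tilde U\cap\{f\geqslant f(x)\}$ is therefore compact. Since $\theta\geqslant j$ over $\tilde U$, this set does not meet $\pi^{-1}(\partial U)$. Thus $f$ has a local maximum over $F_k$ at a point where $\theta>0$. This is absurd, and (4.1) follows.

Let $V\subseteq U$ be a smaller box about $p$ such that $f\geqslant0$ over $V^+$. By (4.1), no point of $F_k\cap\{\theta\geqslant j+2\}$ lies over $V^+$. Let $\beta\geqslant0$ be supported in the interior of $V$, with $\beta(p)>0$, and so small in the $C^2$ sense that $f+\beta$ is convex. Suppose that $x\in F_k$ lies over $V$, and that
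$$\theta(x)\geqslant j+4,\qquad(f+\beta)(x)>0.$$
Let $\tilde V$ be the lift of $V\setminus V^+$ containing $x$. Since $\theta\geqslant j+2$ over $\tilde V$, the set $F_k\cap\tilde V$ is compact. By (4.1), $f+\beta<0$ at those of its points which lie over $\partial V$. Thus $f+\beta$ has a local maximum over $F_k$, which is again absurd.

It follows that $f+\beta\leqslant0$ over $Z$ near $p$. Since $(f+\beta)(p)>0$, $p$ is not in $Z$. $\square$

We say that $\rho$ **supports** $Z$ at $p\in Z$ if $\rho$ is convex near $p$, vanishes at $p$, and is negative at all other points of $Z$ near $p$. By Proposition 4.2, $p$ then lies in $\Gamma$.

**Proposition 4.4**

*If $\rho$ supports $Z$ at $p$, then $p$ is a critical point of $\rho|_\Gamma$.*

**Proof:** Suppose the contrary. We first show that $Z$ lies in a cusp about $\Gamma$. For $\gamma\in]0,1[$ and $t>0$, define $f_t=\rho+tr^\gamma$, and denote $\sigma=t\gamma r^{\gamma-1}$. Let $e$ be the unit vector field which circles $\Gamma$. Then
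$$\nabla f_t=\nabla\rho+\sigma\nabla r,\qquad\mathrm{Hess}(f_t)=\mathrm{Hess}(\rho)+\frac\sigma r\big(e\otimes e-(1-\gamma)\,dr\otimes dr+O(r)\big).$$
Near $p$, the component of $\nabla f_t$ orthogonal to both $e$ and $\nabla r$ is bounded away from $0$, and its component along $e$ is bounded. Both bounds are independent of $t$ and $\gamma$. The trace of $e\otimes e$ over $P:=\nabla f_t^\perp$ is therefore at least some constant $b>0$. Fix $\gamma$ such that $\Lambda(1-\gamma)<b/4$. Then, near $p$,
$$L(A_{f_t})\geqslant L\left(\frac{\mathrm{Hess}(\rho)|_P}{|\nabla f_t|}\right)+\frac{b\,\sigma}{2r|\nabla f_t|}.$$
If $\sigma$ is less than a small constant, the first term exceeds $\psi$, by continuity. Otherwise, the first term is bounded below, and the second is at least a constant multiple of $1/r$. There is thus a small closed ball $V$ about $p$ such that $f_t$ is convex over $V\setminus\Gamma$ for all $t$.

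Fix $t$ so small that $f_t<0$ over $Z\cap\partial V$. By Proposition 4.2, the maximum of $f_t$ over $Z\cap V$ is attained in $\Gamma$, and is therefore $0$. Thus, over $Z\cap V$,
$$r^\gamma\leqslant-\rho/t\leqslant C\,\mathrm{Dist}(\cdot,p).\tag{4.2}$$

Now let $h:\mathbb R^{n-1}\to[0,1]$ be smooth, equal to $0$ near the origin and to $1$ along the unit sphere. Over the box $U=\{|y|\leqslant s,\ |z|\leqslant s/m\}$, where $m\geqslant1$, define
$$f=z_1+\frac ms z_2^2-s\,h(y/s).$$
Here $\partial_{z_1}f=1$, and $|df|$ is bounded independently of $m$ and $s$. The trace of $dz_2\otimes dz_2$ over $\nabla f^\perp$ is therefore bounded away from $0$, and
$$L(A_f)\geqslant(cm-C)/s.$$
Thus $f$ is convex for $m$ fixed and large and for all small $s$. By (4.2), $r=o(s)$ over $Z\cap U$. Consequently, $Z$ meets $\partial U$ only where $|y|=s$, and there $f\leqslant o(s)-s<0$. Conditions (ii) and (iii) of Proposition 4.3 are immediate. Thus $p\notin Z$, which is absurd. $\square$

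**Proof of Lemma 4.1:** Let $p$ be a point of $Z$ furthest from the centre of $B_R$. If $Z$ consists only of this centre, we first move the centre slightly. Since $M$ is a Hadamard manifold, $A_d(p)\geqslant R^{-1}\mathrm{Id}$. Subtracting from $d$ a constant and a quartic term, we obtain a function $\rho$ which supports $Z$ at $p$.

We first arrange for $\rho|_\Gamma$ to have a non-degenerate local maximum at $p$. Denote $\rho_0(y)=\rho(y,0)$. For small $v\in\mathbb R^{n-1}$, let $m(v)$ be the maximum of $\rho+v\cdot y$ over $Z$ in a fixed small closed ball about $p$. Any point where it is attained is close to $p$. By Propositions 4.2 and 4.4, such a point has the form $(y_v,0)$, where
$$-D\rho_0(y_v)=v.$$
The function $m$ is convex in the usual sense, and $y_v$ is a subgradient of $m$ at $v$. By Sard's theorem, we may choose a small regular value $v$ of $-D\rho_0$ at which $m$ is differentiable. Then $y_{v'}\to y_v$ as $v'\to v$, so that $v'\mapsto y_{v'}$ is the local inverse of $-D\rho_0$. This map is monotone, and so $D^2\rho_0(y_v)<0$. We replace $p$ by $(y_v,0)$, and $\rho$ by $\rho+v\cdot y$ less a constant and a quartic term.

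Now $q:=-\rho_0$ is non-negative near $0$, $Dq(0)=0$ and $D^2q(0)>0$. Rescaling $\rho$ and rotating the normal frame, we suppose that $\nabla\rho(p)=\partial_{z_1}$. We deform the level set of $\rho$ so that it contains a piece of $\Gamma$, using a logarithmic cut-off (compare Bär and Hanke [2]).

Let $\chi:\mathbb R\to[0,1]$ be smooth, equal to $0$ over $]-\infty,3/2]$ and to $1$ over $[2,\infty[$. For $x=(y,z)$ and small $s$, define $\chi_s(x)=\chi(\log|x|/\log s)$, so that
$$|x||D\chi_s|+|x|^2|D^2\chi_s|=O(1/|\log s|).$$
Over the box $U=\{|y|,|z|\leqslant s\}$, define $f=\rho+\chi_sq$. Since $q=O(|x|^2)$, as $s\to0$,
$$df=d\rho(p)+o(1),\qquad\mathrm{Hess}(f)\geqslant\mathrm{Hess}(\rho)(p)-o(1).$$
Thus, for small $s$, $f$ is convex and $\partial_{z_1}f\geqslant1/2$. Over $Z\cap\partial U$, $f=\rho<0$. Along $\Gamma$, $f=-(1-\chi_s)q$, which is non-positive and vanishes near $p$. By Proposition 4.3, $p\notin Z$. This is absurd, and the lemma follows. $\square$

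## 5 - The Perron Family.

Fix $\eta\leqslant\eta_0$, and define
$$X^-=\{\theta\leqslant0\}\cap\big(\partial X_\eta\cup\{d\geqslant R+1\}\big).$$
Closures and boundaries of subsets are taken in $X_\eta$. Let $\mathcal P$ be the family of all relatively open subsets $O\subseteq X_\eta$ such that:

(i) $X^-\subseteq O$;

(ii) near every $x\in\partial O$, $O=X_\eta\cap\{f_1<0\}\cap\dots\cap\{f_m<0\}$, for some $(K,\phi)$-convex functions $f_i$ vanishing at $x$; and

(iii) $O$ is outward minimising in $X_\eta^o$.

This family is preserved by finite intersections and by $\tau$.

**Proposition 5.1**

*There exists $O_0\in\mathcal P$ such that $d<R$ over $O_0\cap\{\theta>0\}$.*

**Proof:** The first two derivatives of $\theta$ are bounded over $X_\eta$, by $C$, say. Let $u=\theta+md^2/2$. For large $m$, $\mathrm{Hess}(u)>0$. Moreover, where $d\leqslant R$ and $du\neq0$,
$$A_u\geqslant\frac{m-C}{mR+C}\,\mathrm{Id},$$
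so that $u$ is $(K,\phi)$-convex there. Choose $c\in]0,1[$ such that $c+mR^2/2$ is a regular value of $u$, and define
$$O_0=\{\theta<c+m(R^2-d^2)^+/2\}.$$
Since $\theta$ is integer valued where $d\geqslant R$, the boundary of $O_0$ lies in $\{d<R\}$, where it is a level set of $u$. This yields (i), (ii) and the stated property. The fields $\nabla u/\sqrt{|\nabla u|^2+s^2}$ have positive divergence, and (iii) follows by calibration upon letting $s$ tend to $0$. $\square$

**Proposition 5.2**

*Choose $O\in\mathcal P$, and let $W\subseteq U$ be open subsets of $X$ disjoint from $X^-$. Suppose that:*

*(i) $(\overline O\cap U)\setminus W$ is compact;*

*(ii) near every point of $\overline O\cap U\cap\partial W$, $W=\{f<0\}$ for some $(K,\phi)$-convex function $f$; and*

*(iii) $\mathrm{Per}(Q\cap W)\leqslant\mathrm{Per}(Q)$ whenever $Q\subseteq O\cap U$ and $Q\setminus W$ is relatively compact in $U\cap X_\eta^o$.*

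*Then $O':=O\setminus(U\setminus W)$ is an element of $\mathcal P$.*

**Proof:** Only the outward minimising property requires comment. If $Q\setminus O'$ is relatively compact in $X_\eta^o$, then, by (iii) and the outward minimising property of $O$,
$$\mathrm{Per}(Q\cap O')\leqslant\mathrm{Per}(Q\cap O)\leqslant\mathrm{Per}(Q).\qquad\square$$

We call $O'$ a **cut** of $O$. Define
$$E=\bigcap_{O\in\mathcal P}\overline O,\qquad E^*=\overline{X_\eta\setminus E},\qquad\Sigma_\eta=E\cap E^*\cap X_\eta^o.$$
By the Lindelöf property, there is a decreasing sequence $(O_j)$ in $\mathcal P$ such that $E=\bigcap_j\overline O_j$.

**Proposition 5.3**

*(i) $E\subseteq\tau E$, and $E\subseteq O$ for all $O\in\mathcal P$;*

*(ii) $E$ is a viscosity solution in $X_\eta^o$;*

*(iii) $d<R$ over $E\cap\{\theta>0\}$ and over $E^*\cap\{\theta\leqslant0\}$; and*

*(iv) $\theta\leqslant N$ over $E$, and $\theta\geqslant-N$ over $E^*$, where $N$ is independent of $\eta$.*

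**Proof:** Since $\tau\mathcal P\subseteq\mathcal P$, $E\subseteq\tau E$.

We claim that $E$ is a subsolution of $(K,\phi)$ at every $x\in E\setminus X^-$, including points of $\partial X_\eta$. Otherwise, there is a small ball $U$ about $x$ and a function $f$, $(K,\phi)$-convex over $\overline U$, which is positive at $x$ and negative over $E\cap\partial U$. For large $j$, it is negative over $\overline O_j\cap\partial U$. By (2.1), $\nabla f/|\nabla f|$ calibrates $W=U\cap\{f<0\}$. The closure of the resulting cut of $O_j$ does not contain $x$, which is absurd.

If $x\in E\cap\partial O$, then $x\notin X^-$, and the function $f_1$ defining $O$ has a local maximum over $E$ at $x$. This is impossible, and (i) follows. In particular, $E^*$ is the local Hausdorff limit of the closed sets $X_\eta\setminus O_j$.

Each of these sets is a subsolution of the dual in $X_\eta^o$. Indeed, suppose that $g$ has a local maximum over it at $x$, with $dg(x)\neq0$. Then $x\in\partial O_j$, and $g$ has a local maximum over $\{f_1\geqslant0\}$. Thus $A_g\leqslant-A_{f_1}$ at $x$, and so $K^*(A_g)<-\phi$. Moreover, these sets do not meet $\partial X_\eta\cap\{\theta\leqslant0\}$. It follows that $E^*$ is a subsolution of the dual in $X_\eta^o$, and also at all points of $\partial X_\eta\cap\{\theta<0\}$.

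The first part of (iii) follows from Proposition 5.1. For every integer $m\leqslant0$, the set $E^*\cap\{\theta=m,\ d\geqslant R\}$ is compact, since $X^-\subseteq E$. If it were non-empty, $d$ would have a local maximum over $E^*$. This is impossible, since $K^*(A_d)>0\geqslant-\phi$, and (iii) follows. In particular, $X^-\cap X_\eta^o$ lies in the interior of $E$, and (ii) follows. Finally, (iv) follows by Lemma 4.1. $\square$

## 6 - Flat Solutions.

We now write points of $\mathbb R^{n+1}$ as $(x',z)$. We denote by $\mathbb B_s$ and $D_s$ the balls of radius $s$ in $\mathbb R^{n+1}$ and $\mathbb R^n$. In this section and the next, constants only depend on $n$ and on an upper bound for $\Lambda$, unless otherwise stated.

Magnifying lengths by $1/s$ replaces $K$ by $sK(\cdot/s)$, which also satisfies (1.1), and $\phi$ by $s\phi$. A **$\delta$-chart** is an identification of an open subset of $X_\eta^o\setminus X^-$ with $\mathbb B_2$ such that, after some magnification, the metric $g$ and the function $\phi$ satisfy
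$$|g-g_0|\leqslant\delta_0,\qquad|Dg|+\phi\leqslant\delta.$$
Here $g_0$ is the Euclidean metric and $\delta_0$ is a small, fixed constant. Normal coordinates at a small scale $s$ yield $O(s)$-charts, uniformly in $\eta$. **Zooming** in on a ball $\mathbb B_{2s}(x)$ of a $\delta$-chart yields an $s\delta$-chart. We rotate charts freely. A chart is **$\epsilon$-flat** if $0\in\Sigma_\eta$ and $|z|\leqslant\epsilon$ over $\Sigma_\eta\cap\mathbb B_2$.

Let $F$ be a subsolution of $(K,\phi)$, or of its dual, in a $\delta$-chart. If $z-v(x')$ has a local maximum over $F$ at a point where $|Dv|\leqslant1$, then, by (1.1),
$$\mathcal M_0(-D^2v)\leqslant C\delta\tag{6.1}$$
at this point, where $\mathcal M_0$ is a minimal Pucci operator with fixed constants.

We use the following results from Caffarelli and Cabré [5]. In the first two, $w:D_{3/4}\to[0,1]$ is continuous and satisfies $\mathcal M_0(D^2w)\leqslant\delta'\leqslant1$ in the viscosity sense.

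(A) There exists $p>0$ such that $\|w\|_{L^p(D_{1/2})}\leqslant C(\inf_{D_{1/4}}w+\delta')$ (Theorem 4.8).

(B) There exists $p>0$ such that, at all points of $D_{1/2}$ outside a set of measure at most $Ct^{-p}$, $w$ is touched from below over $D_{5/8}$ by a paraboloid of opening $t$ (Lemma 7.8).

(C) Viscosity solutions of uniformly elliptic equations $G(D^2u)=0$ satisfy interior $C^{1,\alpha}$ estimates (Corollary 5.7).

(D) Let $G(A,x)$ be uniformly elliptic and concave or convex in $A$, with $|G(A,x)-G(A,y)|\leqslant C(1+|A|)|x-y|^\alpha$. Then viscosity solutions of $G(D^2u,x)=0$ are $C^{2,\alpha'}$ for some $\alpha'>0$ (Theorems 6.6 and 8.1).

**Proposition 6.1**

*For all $\sigma>0$, there exist $\epsilon_0,c>0$ with the following property. Suppose that $\epsilon\leqslant\epsilon_0$ and $\delta\leqslant c\epsilon$. Let $F\subseteq\mathbb B_2\cap\{z\leqslant\epsilon\}$ be a relatively closed set satisfying (6.1). If $F$ has a point over $D_{1/4}$ at which $z\geqslant(1-c)\epsilon$, then the projection of $F\cap\{z>\epsilon/2\}$ covers $D_{1/2}$ up to a set of measure $\sigma$.*

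**Proof:** Over $D_1$, define
$$w(x')=\inf\big(\{\epsilon\}\cup\{\epsilon-z:(x',z)\in F\}\big),\qquad\tilde w(x')=\inf_{y'}\big(w(y')+|x'-y'|\big).$$
Then $0\leqslant\tilde w\leqslant w\leqslant\epsilon$, and $\tilde w$ is $1$-Lipschitz. A function touching $\tilde w$ from below in $D_{3/4}$ has gradient of length at most $1$, and one of its translates touches $w$ from below. By (6.1), $\mathcal M_0(D^2\tilde w)\leqslant C\delta$ in the viscosity sense. By (A), for small $c$, $\tilde w<\epsilon/2$ over $D_{1/2}$ outside a set of measure $\sigma/2$.

By (B), outside another set of measure $\sigma/2$, $\tilde w$ is touched from below by a paraboloid whose gradient has length at most $C(\sigma)\epsilon<1$. At such a point, $\tilde w=w$, since otherwise $\tilde w$ would decrease with unit slope towards the point $y'$ realising the infimum. The result follows. $\square$

Since $O_j$ is outward minimising, comparison with its union with a ball yields
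$$\mathrm{Per}(O_j;\mathbb B_s(x))\leqslant Cs^n.$$
After extracting a subsequence, the perimeter measures of the $O_j$ thus converge in $X_\eta^o$ to a measure $\mu$, supported in $\Sigma_\eta$.

**Proposition 6.2**

*For small $\delta$, in every $\delta$-chart such that $0\in\Sigma_\eta$,*
$$\mathrm{Vol}(\mathbb B_{1/4}\setminus E)\geqslant c,\qquad c\leqslant\mu(\mathbb B_1)\leqslant C.$$

**Proof:** The upper bound has just been shown. For large $j$, there is a point $x\notin O_j$ close to $0$. The function $m(s)=\mathrm{Vol}(\mathbb B_s(x)\setminus O_j)$ is positive, since the complement of $O_j$ is locally a union of closed smooth domains. The outward minimising property gives $\mathrm{Per}(O_j;\mathbb B_s(x))\leqslant Cm'(s)$ for almost all $s$. By the isoperimetric inequality, $m^{n/(n+1)}\leqslant Cm'$, and the volume bound follows.

For $y\in\mathbb B_{1/4}\setminus E$, let $\ell(y)\leqslant1/4$ be its Euclidean distance to $E$, attained at $x$, say. Zoom in about $x$ by a factor of $s\ell(y)$, with $y$ lying vertically above $x$. In the new chart, $E$ lies below height $Cs$. Choose $\sigma=\mathrm{Vol}(D_{1/2})/2$ and $\epsilon=\epsilon_0$ in Proposition 6.1. For $s$ a small constant, this proposition applies to $E$ after a vertical translation.

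Thus half of the vertical lines over $D_{1/2}$ meet $E\subseteq O_j$ at height at most $\epsilon$. For large $j$, these lines leave $\overline O_j$ before height $1/2$. Returning to the original chart,
$$\mu(\mathbb B_{2\ell(y)}(y))\geqslant c\,\ell(y)^n.$$
By Vitali's lemma, there are disjoint balls $\mathbb B_{2\ell_i}(y_i)$ of this kind whose $5$-fold enlargements cover $\mathbb B_{1/4}\setminus E$. Hence
$$\mu(\mathbb B_1)\geqslant c\sum_i\ell_i^n\geqslant c\sum_i\ell_i^{n+1}\geqslant c'.\qquad\square$$

**Proposition 6.3**

*For small $\epsilon$ and $\delta$, in every $\epsilon$-flat $\delta$-chart, after changing the sign of $z$ if necessary,*
$$E\cap\mathbb B_2\subseteq\{z\leqslant\epsilon\},\qquad E^*\cap\mathbb B_2\subseteq\{z\geqslant-\epsilon\}.\tag{6.2}$$

**Proof:** Each component of $\mathbb B_2\cap\{|z|>\epsilon\}$ lies either in the interior of $E$ or in its complement. By Proposition 6.2, they do not both lie in $E$. Suppose that neither does. We show that a hole can then be cut through $E$.

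Let $U=D_1\times]-1,1[$. For large $j$, $|z|\leqslant2\epsilon$ over $\overline O_j\cap U$. Define
$$f=mz^2-|x'|^2,\qquad W=U\cap\{f<-1/4\}.$$
Where $1/4\leqslant|x'|\leqslant1$ and $|z|\leqslant m^{-2}$, the gradient of $f$ is almost horizontal, and its length is bounded above and below. For large $m$, both $K(A_f)$ and $\mathrm{Tr}(A_f)$ are therefore at least $cm$ there.

Let $\chi(x')\in[0,1]$ be a fixed cut-off function, equal to $0$ for $|x'|\leqslant1/4$ and to $1$ for $|x'|\geqslant1/2$. Define
$$\xi=\chi\frac{\nabla f}{|\nabla f|}+(1-\chi)\frac z{4\epsilon}\partial_z.$$
This is the outward unit normal along $\partial W$. If $2\epsilon\leqslant m^{-2}$, then, where $|z|\leqslant2\epsilon$,
$$|\xi|\leqslant1,\qquad\mathrm{div}(\xi)\geqslant\min(cm,c/\epsilon)-C.$$
Fixing $m$ large and then taking $\epsilon$ small, $\xi$ is a calibration, and $W$ defines a cut of $O_j$. This cut does not contain $0\in E$, which contradicts Proposition 5.3. $\square$

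**Proposition 6.4**

*There exist $\epsilon_0,c>0$ such that, if (6.2) holds in a $\delta$-chart, with $\epsilon\leqslant\epsilon_0$ and $\delta\leqslant c\epsilon$, then, over $D_{1/4}$, either $E\subseteq\{z\leqslant(1-c)\epsilon\}$ or $E^*\subseteq\{z\geqslant-(1-c)\epsilon\}$.*

**Proof:** Suppose the contrary, and choose $j$ large. Apply Proposition 6.1 to $E$, and to the complement of $O_j$ with the sign of $z$ reversed. Outside a subset of $D_{1/2}$ of measure $2\sigma$, every vertical line then meets $O_j$ above height $\epsilon/2$, and meets its complement below height $-\epsilon/2$.

By Sard's theorem, almost every such line meets both of these sets in intervals. It also lies in $O_j$ below height $-\epsilon$, and outside $O_j$ near height $2\epsilon$. It therefore crosses the boundary at least three times. Denoting $Y=\overline D_{1/2}\times[-2\epsilon,2\epsilon]$, and comparing $O_j$ with $O_j\cup Y$, we obtain
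$$3(1-C\delta_0)(\mathrm{Vol}(D_{1/2})-2\sigma)\leqslant\mathrm{Per}(O_j;Y)\leqslant(1+C\delta_0)(\mathrm{Vol}(D_{1/2})+C\epsilon).$$
This is absurd for small $\delta_0$, $\sigma$ and $\epsilon$. $\square$

**Proposition 6.5**

*There exist $\epsilon_1,\delta_1,\alpha>0$ such that, in every $\epsilon_1$-flat $\delta_1$-chart, $E\cap\mathbb B_{1/4}$ is the subgraph of a function whose $C^{1,\alpha}$ norm is at most $C$.*

**Proof:** We follow Savin's compactness argument [22]. We claim that there exists $s\in]0,1/8[$ such that, for small $\epsilon$, zooming in on the origin of an $\epsilon$-flat $\epsilon^2$-chart by a factor of $s$ yields, after rotation, an $\epsilon/2$-flat chart.

Consider a sequence of counterexamples, with $\epsilon_k\to0$, and stretch $\Sigma_\eta$ vertically by $1/\epsilon_k$. By Proposition 6.3, (6.2) holds. About any point over $D_{1/2}$, Proposition 6.4 may be iterated a number of times which tends to infinity with $k$. Each iteration reduces the scale by a fixed factor and the vertical oscillation by another. By the Arzelà–Ascoli theorem, the stretched sets subconverge over $D_{1/2}$ to the graph of a Hölder function $u$, with $u(0)=0$ and $|u|\leqslant1$.

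The metrics subconverge to a constant one, and the operators $\epsilon_k^{-1}K_k(\epsilon_k\,\cdot)$ subconverge to a uniformly elliptic one. The terms arising from $Dg$ and $\phi$ are $O(\epsilon_k)$ after stretching. Testing $E$ and $E^*$ with the functions $\pm(z-\epsilon_kv(x'))$, we see that $u$ is a viscosity solution of a uniformly elliptic equation $G(D^2u)=0$. By (C), $u$ differs from a linear function by at most $Cs^{1+\alpha}$ over $D_{2s}$. When $Cs^\alpha\leqslant1/4$, this is a contradiction, and the claim follows.

Since $s\epsilon^2\leqslant(\epsilon/2)^2$, the claim may be iterated about every point of $\Sigma_\eta\cap\mathbb B_{1/2}$. At scale $s^m$ about such a point, $\Sigma_\eta$ is thus $C2^{-m}\epsilon_1$-flat, and the normal directions at successive scales differ by at most $C2^{-m}\epsilon_1$. These directions converge to a Hölder continuous normal field close to the vertical, and the result follows. $\square$

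## 7 - The Singular Set.

Consider a sequence of $\delta_k$-charts centred on points of $\Sigma_\eta$, with $\delta_k\to0$. All the data may vary with $k$, provided that $\Lambda$ remains bounded. After extraction, the sets $E$ and $E^*$ converge in the local Hausdorff sense to $E_\infty$ and $E^*_\infty$. Since any segment from $E$ to $E^*$ meets $\Sigma_\eta$, the latter converges to $\Sigma_\infty:=E_\infty\cap E_\infty^*$. The measures $\mu$ converge to a measure $\mu_\infty$, supported in $\Sigma_\infty$, such that
$$cs^n\leqslant\mu_\infty(\mathbb B_s(x))\leqslant Cs^n\tag{7.1}$$
for all $x\in\Sigma_\infty\cap\mathbb B_1$ and $s\leqslant1/2$. In particular, $\Sigma_\infty\cap\mathbb B_1$ has zero volume, and the sets $E$ also converge in $L^1(\mathbb B_1)$. Finally, $E_\infty$ satisfies (6.1) in every direction, with $\delta=0$. The properties (6.1) and (7.1) pass to limits of dilations.

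**Proposition 7.1**

*There exist $\delta_2,c>0$ such that, in every $\delta_2$-chart with $0\in\Sigma_\eta$, there exist $x\in\Sigma_\eta\cap\mathbb B_{3/4}$ and $s\in[c,1/8]$ such that zooming in about $x$ by a factor of $s$ yields an $\epsilon_1$-flat $\delta_1$-chart.*

**Proof:** Otherwise, there is a limit as above in which $\Sigma_\infty$ is not $\epsilon_1/2$-flat in any small ball centred on $\Sigma_\infty\cap\mathbb B_{3/4}$.

By Proposition 6.2, $E_\infty^*\cap\overline{\mathbb B}_{1/4}$ has positive volume. Since $\Sigma_\infty$ has none, some point of $\overline{\mathbb B}_{1/4}$ lies outside $E_\infty$. Dilate about the closest point of $E_\infty$ to it, and let $(E',\Sigma',\mu')$ be a subsequential limit. After rotation, $0\in E'\subseteq\{z\leqslant0\}$.

Apply Proposition 6.1 to vertical translates of $E'$, letting first $\epsilon$ and then $\sigma$ tend to $0$. This shows that $E'$, and therefore $\Sigma'$, contains the disk $D_{1/2}$ of the hyperplane $P=\{z=0\}$.

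The restriction of $\mu'$ to the complement of $P$ is a Radon measure which gives no mass to $P$. It therefore has zero $n$-dimensional density at $\mathcal H^n$-almost every point of $P$. Let $x\in D_{1/2}$ be such a point. By the lower bound of (7.1), $\Sigma'\cap\mathbb B_s(x)$ lies within $o(s)$ of $P$. Thus $\Sigma'$ is $\epsilon_1/4$-flat in some ball. It follows that $\Sigma_\infty$ is $\epsilon_1/2$-flat in some small ball, which is absurd. $\square$

We now use the classical regularity theory of minimisers (see [16] and [18]). For $n\leqslant6$ and $\sigma\geqslant0$, local minimisers of $\mathrm{Per}-\sigma\mathrm{Vol}$ have smooth boundary, of mean curvature $\sigma$. Their curvature is bounded over compact subsets, uniformly for metrics which are $C^3$ close to $g_0$.

**Proposition 7.2**

*Let $n\leqslant6$. There exist $\epsilon_n,\delta_3,c>0$ such that, if $\Lambda\leqslant1+\epsilon_n$, then, in every chart with $0\in\Sigma_\eta$ and $\|g-g_0\|_{C^3}+\phi\leqslant\delta_3$, the conclusion of Proposition 7.1 holds with $x=0$.*

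**Proof:** Consider a sequence of counterexamples, with $\Lambda_k\to1$, $g_k\to g_0$ and $\phi_k\to0$. By Propositions 6.5 and 7.1, $\Sigma_\infty$ is the support of the perimeter measure of $E_\infty$ in $\mathbb B_1$. It thus suffices to show that $E_\infty$ minimises perimeter near $0$, for $\Sigma_\infty$ is then smooth there. Observe that $E_\infty$ is outward minimising, being a limit of such sets.

Choose $t\in]1/2,1[$ such that $\mathcal H^n(\Sigma_\infty\cap\partial\mathbb B_t)=0$, and choose $\sigma>0$. Let $V$ be a smooth open neighbourhood of $E_\infty\cap\overline{\mathbb B}_1$, with boundary transverse to $\partial\mathbb B_t$, such that
$$\mathcal H^n((V\setminus E_\infty)\cap\partial\mathbb B_t)\leqslant\sigma.$$
Let $W_k$ minimise $\mathrm{Per}-\sigma\mathrm{Vol}$, with respect to $g_k$, amongst sets which coincide with $V$ outside $\mathbb B_t$. It is outward minimising in $\mathbb B_t$.

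Choose $p\in E_\infty\cap\partial\mathbb B_t$. For small $s$, the lens $Y=\mathbb B_t\cap\{|x+p|>2t-s\}$ meets $\partial\mathbb B_t$ only inside $V$. The spheres about $-p$ are mean convex, and so, by calibration, adding $Y$ to $W_k$ does not increase its perimeter. Since it cannot increase its volume either, $Y\subseteq W_k$.

The sets $W_k$ therefore contain a fixed neighbourhood of $E_\infty\cap\partial\mathbb B_t$. Consequently, there exists $t'<t$ such that, for all large $k$ and all $j$ large relative to $k$,
$$(\overline O_j\cap\mathbb B_t)\setminus W_k\subseteq\overline{\mathbb B}_{t'}.$$
Over this ball, the curvature of $\partial W_k$ is bounded independently of $k$. Thus, for large $k$,
$$K_k(\partial W_k)\geqslant\sigma-C(\Lambda_k-1)>\phi_k.$$
Hence $W_k$ defines a cut of $O_j$, and so $E\cap\mathbb B_t\subseteq W_k$. Any $L^1$ limit $W$ of the $W_k$ therefore contains $E_\infty\cap\mathbb B_t$, up to a null set.

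Now let $Q$ coincide with $E_\infty$ outside a compact subset of $\mathbb B_t$. Using first that $E_\infty$ is outward minimising, and then the minimising property of the $W_k$, we obtain
$$\mathrm{Per}(E_\infty;\mathbb B_t)\leqslant\mathrm{Per}(W;\overline{\mathbb B}_t)+\sigma\leqslant\mathrm{Per}(Q;\mathbb B_t)+C\sigma.$$
Since $\sigma$ is arbitrary, the result follows. $\square$

## 8 - The Plateau Problem.

**Proof of Theorem 1.1:** Let $\eta$ tend to $0$. Along a subsequence, the sets $E$, $E^*$ and $\Sigma_\eta$ and the measures $\mu$ converge locally in $X$. We denote their limits by $E$, $E^*$, $\tilde\Sigma=E\cap E^*$ and $\mu$. By Proposition 5.3, $E$ and $E^*$ are subsolutions of $(K,\phi)$ and of its dual respectively, and
$$E\subseteq\tau E,\qquad\{\theta<-N\}\subseteq E\subseteq\{\theta\leqslant N\},\qquad|\theta|\leqslant N\text{ over }\tilde\Sigma.\tag{8.1}$$
Moreover, $d\leqslant R$ over $\tilde\Sigma$. Equality is impossible, since, by Proposition 5.3(iii), $d$ would then have a local maximum over either $E$ or $E^*$.

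*Regularity.* Call $x\in\tilde\Sigma$ regular if, near $x$, $E$ and $E^*$ are the two sides of a $C^{1,\alpha}$ graph. Let $\tilde S$ be the closed set of all other points of $\tilde\Sigma$. The estimates of Propositions 6.2, 6.5 and 7.1 are uniform in $\eta$. There therefore exists $s_0>0$ such that, for all $x\in\tilde\Sigma$ and all $s\leqslant s_0\min(1,r(x))$:

(a) $cs^n\leqslant\mu(B_s(x))\leqslant Cs^n$; and

(b) $B_s(x)$ contains a ball of radius $cs$ which is centred on $\tilde\Sigma$ and is disjoint from $\tilde S$.

Here $c$ and $C$ only depend on $n$ and $\Lambda$. By (b), regular points are dense in $\tilde\Sigma$. Thus $E^*$ is the closure of the complement of $E$, and $E$ is a viscosity solution. If $n\leqslant6$ and $\Lambda\leqslant1+\epsilon_n$, then, by Proposition 7.2, $\tilde S$ is empty.

Near a regular point, let $u$ be the graph function. Freezing $u$ and $Du$ in the coefficients, $u$ is a viscosity solution of an equation of the form treated in (D). It is thus $C^{2,\alpha'}$, and $K(\tilde\Sigma)=\phi$ in the classical sense. If $K$ is smooth, then so is $u$, by the Schauder estimates.

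*Dimension.* Let $S'$ be a compact subset of $\tilde S$, and let $S'_s$ be its neighbourhood of radius $s$. Choose a maximal $s$-separated subset of $S'$, of cardinality $m$, say. By (a), $\mu(S'_s)\leqslant Cms^n$. Applying (a) and (b) in the disjoint balls of radius $s/2$ about these points, we find that $\mu(S'_s\setminus S'_{c's})\geqslant c'ms^n$, for some $c'>0$. Hence
$$\mu(S'_{c's})\leqslant(1-c'')\mu(S'_s).$$
It follows that $\mu(S'_s)=O(s^\epsilon)$, where $\epsilon>0$ only depends on $n$ and $\Lambda$. By (a), $S'$ is covered by $O(s^{\epsilon-n})$ balls of radius $s$. Thus $\tilde S$ has dimension at most $n-\epsilon$.

*Embeddedness.* Define $S=\pi(\tilde S)$ and $\Sigma=\pi(\tilde\Sigma)\setminus S$. Over a small ball in $M\setminus\Gamma$, by (8.1), the sheets of $E$ project to a nested family of viscosity solutions, all but finitely many of which are empty or fill the ball. In particular, $S$ is relatively closed in $M\setminus\Gamma$. If the boundaries of two of these sets meet at a point of $\Sigma$, then they have the same outward normal there, and one lies to one side of the other. By the strong maximum principle, they coincide near this point. Thus $\Sigma$ is an embedded, oriented hypersurface, covered with locally constant multiplicity.

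*The boundary.* By (a), $\mathcal H^n\leqslant C\mu$ over $\tilde\Sigma$. For large $m$, the region $\{2^{-m}\leqslant r\leqslant2^{1-m}\}$ of $M$ is covered by $O(2^{m(n-1)})$ balls of radius $s_02^{-m-1}$. By (8.1), the number of lifts of each of these balls which meet $\tilde\Sigma$ is bounded independently of $m$. The part of $\tilde\Sigma$ lying over this region thus has volume $O(2^{-m})$. It follows that $\mathcal H^n(\tilde\Sigma)<\infty$.

Define $w:M\setminus\Gamma\to\mathbb Z$ by
$$w(p)=\sum_{\pi(x)=p}\big(\mathbf 1_E(x)-\mathbf 1_{\{\theta<1/2\}}(x)\big).$$
By (8.1), $w$ is bounded. It is supported in $B_R$ and has finite total variation in $M\setminus\Gamma$. Since $\mathcal H^n(\Gamma)=0$, it has bounded variation in $M$, and its derivative gives no mass to $\Gamma$. We define the integral current
$$T=[\Sigma_0]+\partial(w[M]).$$
Then $\partial T=\partial[\Sigma_0]=\Gamma$. Over $M\setminus\Gamma$, $T$ coincides with $\pi_*\partial[E]$. It is therefore locally the sum of the boundaries of the nested sets described above. Since these boundaries carry the same orientation wherever they meet in $\Sigma$, no cancellation occurs. Thus $\mathrm{Spt}(T)=\Gamma\cup S\cup\Sigma$, and $T$ is given by integration over $\Sigma$ with positive multiplicity. This completes the proof. $\square$

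## 9 - Bibliography.

[1] Almgren F. J., Existence and regularity almost everywhere of solutions to elliptic variational problems among surfaces of varying topological type and singularity structure, *Ann. of Math.* **87** (1968), 321–391

[2] Bär C., Hanke B., Local flexibility for open partial differential relations, *Comm. Pure Appl. Math.* **75** (2022), 1377–1415

[3] Bombieri E., De Giorgi E., Giusti E., Minimal cones and the Bernstein problem, *Invent. Math.* **7** (1969), 243–268

[4] Brakke K., Soap films and covering spaces, *J. Geom. Anal.* **5** (1995), 445–514

[5] Caffarelli L., Cabré X., *Fully nonlinear elliptic equations*, Colloquium Publications **43**, Amer. Math. Soc. (1995)

[6] Caffarelli L., Córdoba A., An elementary regularity theory of minimal surfaces, *Differential Integral Equations* **6** (1993), 1–13

[7] Caffarelli L., Nirenberg L., Spruck J., The Dirichlet problem for nonlinear second order elliptic equations III, *Acta Math.* **155** (1985), 261–301

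[8] Caffarelli L., Nirenberg L., Spruck J., Nonlinear second-order elliptic equations V. The Dirichlet problem for Weingarten hypersurfaces, *Comm. Pure Appl. Math.* **41** (1988), 47–70

[9] Duzaar F., Steffen K., Existence of hypersurfaces with prescribed mean curvature in Riemannian manifolds, *Indiana Univ. Math. J.* **45** (1996), 1045–1093

[10] Eichmair M., The Plateau problem for marginally outer trapped surfaces, *J. Differential Geom.* **83** (2009), 551–583

[11] Federer H., Fleming W., Normal and integral currents, *Ann. of Math.* **72** (1960), 458–520

[12] Guan B., Spruck J., The existence of hypersurfaces of constant Gauss curvature with prescribed boundary, *J. Differential Geom.* **62** (2002), 259–287

[13] Hardt R., Simon L., Boundary regularity and embedded solutions for the oriented Plateau problem, *Ann. of Math.* **110** (1979), 439–486

[14] Hildebrandt S., On the Plateau problem for surfaces of constant mean curvature, *Comm. Pure Appl. Math.* **23** (1970), 97–114

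[15] Labourie F., Un lemme de Morse pour les surfaces convexes, *Invent. Math.* **141** (2000), 239–297

[16] Maggi F., *Sets of finite perimeter and geometric variational problems*, Cambridge University Press (2012)

[17] Mei X., Yan J., The asymptotic Plateau problem for hypersurfaces of constant $H_k$ curvature in hyperbolic space, arXiv:2609.01104

[18] Morgan F., Regularity of isoperimetric hypersurfaces in Riemannian manifolds, *Trans. Amer. Math. Soc.* **355** (2003), 5041–5052

[19] Rosenberg H., Hypersurfaces of constant curvature in space forms, *Bull. Sci. Math.* **117** (1993), 211–239

[21] Savin O., Small perturbation solutions for elliptic equations, *Comm. Partial Differential Equations* **32** (2007), 557–578

[22] Savin O., Phase transitions, minimal surfaces and a conjecture of De Giorgi, in *Current developments in mathematics 2009*, Int. Press (2010), 59–113

[23] Smith G., The non-linear Plateau problem in non-positively curved manifolds, arXiv:1004.0374

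[24] Smith G., The Plateau problem for convex curvature functions, arXiv:1008.3545

[25] Trudinger N. S., Wang X.-J., On locally convex hypersurfaces with boundary, *J. Reine Angew. Math.* **551** (2002), 11–32

[26] Wang B., Hypersurfaces of constant higher order mean curvature in hyperbolic space with prescribed asymptotic boundary at infinity, arXiv:2609.01565

[27] White B., The size of the singular set in mean curvature flow of mean-convex sets, *J. Amer. Math. Soc.* **13** (2000), 665–695
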